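# The quantum adjoint representation of a Kac–Moody algebra

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** The adjoint representation of a finite dimensional simple Lie algebra $\mathfrak g$ has a highest weight. It therefore deforms to a module over the quantized enveloping algebra $\mathbf U$, and this module has a canonical basis. Lusztig [L2] identified that basis with an explicit one on which the generators act without signs, and deduced a short construction of the Chevalley groups.

For an infinite dimensional Kac–Moody algebra the adjoint representation has no highest or lowest weight, so the usual theory gives no deformation, no canonical basis and no character formula. In affine type it is known that one should enlarge the representation, by adding a trivial summand before forming loops; see [BFKL] for the resulting crystals. In indefinite type, Kashiwara's extremal weight modules [K2] have canonical bases, but their weight spaces can be infinite dimensional. Their characters have been studied in rank two, by counting paths [SY], [Hi].

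In this paper we construct the quantum adjoint representation $\Lambda$ for every symmetric generalized Cartan matrix. We show that it is simple and has a canonical basis (0.4), and we give a closed formula for its character (0.5).

In general $\Lambda$ is larger than $\mathfrak g$, and the excess has an arithmetic meaning. By Kac's constant term conjecture, proved in [CV] for indivisible roots and in [Ha] in general, the root multiplicities of $\mathfrak g$ are the constant terms of the Kac polynomials. We show that the weight multiplicities of $\Lambda$ are the sums of their constant and linear coefficients (0.6).

As an application we compute the extensions between the adjoint representation and the integrable highest weight modules (4.1). Examples of such extensions were found in [BKPPS] and [CP], and [BKS] asks for their determination in the case of $E_{11}$. We also show that the adjoint representation of $E_{10}$ has no quantum deformation with the same character (4.2). Non-symmetric Cartan matrices are not treated here.

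**0.2.** Let $I$ be a finite set, $Q=\mathbf Z[I]$, $Q^+=\mathbf N[I]$, and let $h:Q\to\mathbf Z$ be the height. We fix a symmetric bilinear form on $Q$ with $i\cdot i=2$ and $m_{ij}:=-i\cdot j\in\mathbf N$ for $i\ne j$. Let $\Gamma$ be the graph with $m_{ij}$ edges between $i$ and $j$. We assume that it is connected.

We fix an $X$-regular and $Y$-regular root datum of this type [L1, 2.2], with weight lattice $\mathcal X\supset Q$ and simple roots $I$. The pairing of $\beta\in Q$, viewed as a sum of coroots, with $\lambda\in\mathcal X$ is written $\beta\cdot\lambda$. We choose the datum so that there is $\rho\in\mathcal X$ with $i\cdot\rho=1$ for all $i$. For $w$ in the Weyl group $W$, let $R_w$ be the set of positive roots $\alpha$ with $w^{-1}\alpha<0$, and put
$$\gamma_w=\rho-w\rho=\sum_{\alpha\in R_w}\alpha .$$

Let $\mathbf U$ be the quantized enveloping algebra over $\mathbf Q(v)$, and let $\dot{\mathbf B}$ be the canonical basis of its modified form $\dot{\mathbf U}$ [L1, 25.2]. Put $[n]=(v^n-v^{-n})/(v-v^{-1})$, $\mathcal A=\mathbf Z[v,v^{-1}]$ and $\mathbf A=\mathbf Q(v)\cap\mathbf Q[[v^{-1}]]$. A *module* is a weight module $M=\bigoplus_{\lambda\in\mathcal X}M^\lambda$ over $\mathbf U$. Let $*$ be the anti-involution of $\mathbf U$ which fixes the $K$'s and satisfies $E_i^*=vK_iF_i$, $F_i^*=vK_i^{-1}E_i$. A bilinear form on $M$ is *contravariant* if $(ux,y)=(x,u^*y)$.

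Let $\mathfrak g$ be the derived Kac–Moody algebra over $\mathbf C$, with generators $e_i,f_i,h_i$ and its $Q$-grading. A *classical module* is an $\mathcal X$-graded $\mathfrak g$-module on which $h_i$ acts by $i\cdot\lambda$ in degree $\lambda$. We write $E_i,F_i$ for the action of $e_i,f_i$ on it. The simple modules of highest weight $\lambda$ are denoted by $L_v(\lambda)$ and, in the classical case, $L(\lambda)$.

**0.3.** Call a module, or a classical module, *short* if each of its weights $\beta$ lies in $Q$ and satisfies $\beta\cdot\beta\le2$. A short module is integrable. The classical module $\mathfrak g$ is short, it is generated by the $e_i$, and $[e_j,[f_i,e_i]]=(i\cdot j)e_j$.

We define $\Lambda$ to be the largest short module generated by elements $X_i$ of weight $i$ $(i\in I)$ such that
$$E_jF_iX_i=(i\cdot j)X_j\qquad(i\ne j).\tag{a}$$
Put $t_i=F_iX_i$ and $X_{-i}=F_i^{(2)}X_i$. Let $\Lambda_{\mathcal A}$ be the smallest $\mathcal A$-submodule which contains the $X_i$ and is stable under all $E_j^{(n)},F_j^{(n)}$. There is a unique involution $x\mapsto\bar x$ of $\Lambda$, semilinear for $v\mapsto v^{-1}$, which fixes the $X_i$ and commutes with all $E_j,F_j$.

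**Theorem 0.4.** (a) *The module $\Lambda$ is simple and its weight spaces are finite dimensional. The $t_i$ form a basis of $\Lambda^0$. There is a unique contravariant form on $\Lambda$ with $(X_i,X_i)=1$ for all $i$.*

(b) *The set*
$$\mathcal B=\{b\in\Lambda_{\mathcal A};\ \bar b=b,\ (b,b)\in1+v^{-1}\mathbf Z[v^{-1}]\}$$
*is a signed basis of $\Lambda_{\mathcal A}$, that is, the union of a basis and its negative. It consists of weight vectors and contains all $X_{\pm i},t_i$. We have $(b,b')\in v^{-1}\mathbf Z[v^{-1}]$ for $b'\neq\pm b$ in $\mathcal B$. The Kashiwara operators preserve the $\mathbf A$-span of $\mathcal B$ and, modulo $v^{-1}$, map $\mathcal B$ to $\mathcal B\cup\{0\}$.*

(c) *Suppose that $\Gamma$ is bipartite, and let $\epsilon:I\to\{\pm1\}$ take opposite values on adjacent vertices. There is a basis $\mathbf B\subset\mathcal B$, containing all $\epsilon(i)X_{\pm i}$ and $\epsilon(i)t_i$, in which every element of $\dot{\mathbf B}$ acts by a matrix with entries in $\mathbf N[v,v^{-1}]$. In particular this holds for $E_i^{(n)},F_i^{(n)}$.*

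In types $A,D,E$ we recover the module and the basis of [L2].

**Theorem 0.5.** *The weights of $\Lambda$ lie in $Q^+\cup(-Q^+)$, we have $\dim\Lambda^{-\beta}=\dim\Lambda^\beta$, and*
$$\sum_{\beta\in Q^+}\dim\Lambda^\beta\,e^\beta=
\frac{\displaystyle\sum_{w\in W}(-1)^{l(w)}e^{\gamma_w}\sum_{\alpha\in R_w}(e^\alpha-e^{-\alpha})}{\displaystyle\sum_{w\in W}(-1)^{l(w)}e^{\gamma_w}}.$$

For $\beta\in Q^+-\{0\}$ let $A_\beta(q)$ be the Kac polynomial. It counts the absolutely indecomposable representations of dimension $\beta$ over $\mathbf F_q$ of any quiver with underlying graph $\Gamma$.

**Theorem 0.6.** *For every $\beta\in Q^+-\{0\}$ we have $\dim\Lambda^\beta=A_\beta(0)+A'_\beta(0)$.*

Thus $A'_\beta(0)=\dim\Lambda^\beta-\dim\mathfrak g^\beta$. Together with the denominator formula, 0.5 expresses this coefficient in terms of the Weyl group.

**0.7.** We use two recent theorems of Fang and He. For a symmetric Cartan datum:

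(a) *the structure constants of the multiplication of $\dot{\mathbf U}$ in the basis $\dot{\mathbf B}$ lie in $\mathbf N[v,v^{-1}]$* [FH2];

(b) *the form on $\dot{\mathbf U}$ of* [L1, 26.1] *satisfies $(z,z')\in\delta_{z,z'}+v^{-1}\mathbf N[[v^{-1}]]$ for $z,z'\in\dot{\mathbf B}$* [FH1].

The construction in 1.3 imitates Kac's construction of a graded Lie algebra from its local part. The arguments in 1.7 and 1.8 are modelled on the theory of cells and $W$-graphs of Kazhdan and Lusztig. In 3.3 and 3.4 we apply the method of Feigin and Stoyanovsky [FS]. Closely related readings of Hua's formula as a character appear in [JN], [MW], and Lie conformal algebras were used for Donaldson–Thomas invariants in [DM].

## 1. Proof of Theorem 0.4

**1.1.** Let $Y$ be a short module. Then $\pm2i$ and $i-j$ $(i\neq j)$ are not weights of $Y$. Put $c_{ji}=E_jF_i:Y^i\to Y^j$, so that $c_{ii}=[2]$. For $x\in Y^i$ put $t(x)=F_ix$ and $x^-=F_i^{(2)}x$.

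Let $\mathbf U_j$ be the rank one subalgebra attached to $j$. The $\mathbf U_j$-module $\bigoplus_nY^{nj}$ is a sum of simple modules of dimension $1$ and $3$, so $F_j=F_j^{(2)}E_j$ on $Y^0$. Hence for $x\in Y^i$,
$$F_jx=E_jx^-=\delta_{ij}t(x),\qquad E_jt(x)=c_{ji}x,\qquad F_jt(x)=(c_{ji}x)^-.\tag{a}$$
We show, for $i\ne j$:

(b) *If $m_{ij}=0$ then $c_{ji}=0$. If $m_{ij}=1$ then $c_{ij}c_{ji}=1$.*

In the first case $i+j$ is not a weight, and $c_{ji}=F_iE_j$. In the second case $c_{ij}c_{ji}=F_jE_iF_iE_j$. Here $E_iF_i=1$ on $Y^{i+j}$ because $2i+j$ is not a weight, and $F_jE_j=1$ on $Y^i$.

A family of vector spaces $P_i$ and maps $c_{ji}:P_i\to P_j$ satisfying (b) and $c_{ii}=[2]$ will be called a *system*.

**1.2.** Let $P=\bigoplus P_i$, where the $P_i\subset Y^i$ are $\mathcal A$-submodules with $c_{ji}P_i\subset P_j$. Then

(a) *$\mathbf U_{\mathcal A}^+P\oplus t(P)\oplus\mathbf U^-_{\mathcal A}P^-$ is stable under all $E_j^{(n)},F_j^{(n)}$.*

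Indeed, for a weight vector $y$ we have $F_j^{(n)}\mathbf U^+_{\mathcal A}y\subset\sum_k\mathbf U^+_{\mathcal A}F_j^{(k)}y$. By 1.1(a),
$$\mathbf U^+_{\mathcal A}(P+t(P)+P^-)=\mathbf U^+_{\mathcal A}P+t(P)+P^-.$$
These facts, and those obtained by exchanging $E$ and $F$, prove (a).

In particular, a short module generated in height $1$ has its weights in $Q^+\cup(-Q^+)$. The results of 1.1 and 1.2 hold also for classical modules, with $v=1$.

**1.3.** We show:

(a) *Every system $P$ over $\mathbf Q(v)$ comes from a short module $Y$ for which $t:\bigoplus_iY^i\to Y^0$ is bijective.*

Take three copies $P,t(P),P^-$ of $\bigoplus P_i$, with $P_i$ placed in the weights $i,0,-i$ respectively. Let $\tilde Y^+$ be generated freely from $P$ by noncommuting operators $E_j$, and $\tilde Y^-$ from $P^-$ by operators $F_j$. On $\tilde Y=\tilde Y^+\oplus t(P)\oplus\tilde Y^-$, define the remaining operators by 1.1(a) and, recursively on $\tilde Y^\pm$, by requiring $E_jF_k-F_kE_j=\delta_{jk}[j\cdot\lambda]$ in weight $\lambda$. By 1.1(a) this relation holds on $t(P)$ too.

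Let $Y=Y^+\oplus Y^0\oplus Y^-$ be the quotient by the largest graded subspace which is stable under all $E_j,F_j$ and is zero in weight $0$. Then $Y^i=P_i$, and an element of $Y^+$ killed by all $F_k$ is zero. For example $E_iP_i=0$, so $Y^{ni}=0$ for $n\ge2$.

Let $i\ne j$, $m=m_{ij}$ and $\gamma=(m+1)i+j$. We claim that $Y^\gamma=0$. This space is spanned by $E_i^{m+1}P_j$ and $E_i^mE_jP_i$. The first is killed by all $F_k$, hence is zero. If $m=0$ the second is zero by symmetry. If $m\ge1$ and $x\in P_i$, put
$$y=E_jx-[m]^{-1}E_ic_{ji}x.$$
Then $F_iy=0$, hence $F_iE_i^{m-1}y=0$. Also $F_jE_i^{m-1}y=0$: for $m\geq2$ it lies in $Y^{mi}$, and for $m=1$ it equals $x-c_{ij}c_{ji}x$. Thus $E_i^{m-1}y=0$, and $E_i^mE_jx\in E_i^{m+1}P_j=0$.

The Serre element of degree $\gamma$ therefore kills $Y^0$. It commutes with all $F_k$, so it kills $Y^-$ and, by induction on height, $Y^+$. The other Serre relations follow by symmetry, so $Y$ is a module. It is integrable since all $E_j,F_j$ act nilpotently on $P$.

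The set of weights of $Y$ is $W$-stable, lies in $Q^+\cup(-Q^+)$ and contains no $ni$ with $|n|\ge2$. Hence a weight $\beta$ with $\beta\cdot\beta>0$ can be moved to some $\pm i$ by simple reflections which decrease $|h(\beta)|$. So $Y$ is short. This proves (a).

**1.4.** Apply 1.3(a) to the system $P_i=\mathbf Q(v)$, $c_{ji}=i\cdot j$ $(i\ne j)$. With 1.2, we see that $X_{\pm i}$ is a basis of $\Lambda^{\pm i}$, that the $t_i$ form a basis of $\Lambda^0$, and that all weight spaces of $\Lambda$ are finite dimensional.

Until the end of 1.11 we fix $i\in I$. Let $S=S(i)$ be the largest short module generated by one element $X$ of weight $i$.

A *path* is a sequence $p=(i_0,\dots,i_r)$ with $i_0=i$ whose consecutive terms are adjacent in $\Gamma$. It is *reduced* if it has no three consecutive terms $j,k,j$ with $m_{jk}=1$. Let $p'$ be the sequence $p$ without its last term, and put $X_p=c_{i_ri_{r-1}}\cdots c_{i_1i_0}X$. We show:

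(a) *The $X_p$, for reduced paths $p$ ending in $j$, form a basis of $S^j$. The map $t:\bigoplus_jS^j\to S^0$ is bijective.*

Spanning and surjectivity follow from 1.1(b) and 1.2. For the rest, apply 1.3(a) to the system with the reduced paths as basis, defined as follows. If $p$ ends in $j$ and $k$ is adjacent to $j$, then $c_{kj}p=pk$ when $pk$ is reduced, and $c_{kj}p=p'$ otherwise.

**1.5.** A *based module* $(M,B)$ is defined as in [L1, 27.1.2], except that finite dimensionality is replaced by the following condition: for each $j$, $M$ is a union of finite dimensional $\mathbf U_j$-submodules spanned by subsets of $B$. A subspace is *based* if it is spanned by a subset of $B$. Based submodules, and the quotients by them, are based modules.

Let $M_{\mathbf Z},M_{\mathcal A},M_{\mathbf A}$ be the spans of $B$ over these rings, and let $M_{\mathbf C}$ be the classical module obtained from $M_{\mathcal A}$ at $v=1$. The Kashiwara operators $\tilde E_j,\tilde F_j$ preserve $M_{\mathbf A}$. Modulo $v^{-1}$ they induce maps $\tilde e_j,\tilde f_j:B\to B\cup\{0\}$, which we extend linearly to $M_{\mathbf Z}$.

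Let $l_j(b)+1$ be the number of elements in the $j$-string of $b$. Let $M[j,n]$ be the sum of the simple $\mathbf U_j$-submodules of dimension $>n$. Applying [L1, 27.1, 27.2] to $\mathbf U_j$ gives:

(a) *$M[j,n]$ is spanned by the $b$ with $l_j(b)\ge n$. The quotient $M[j,n]/M[j,n+1]$ is a direct sum of simple $\mathbf U_j$-modules whose canonical bases are the $j$-strings with $n+1$ elements.*

Since $(E_jM)^\beta=M^\beta\cap M[j,1-j\cdot\beta]$, it follows that:

(b) *$E_jM$ is spanned by the $b$ with $\tilde f_jb\ne0$, and $F_jM$ by the $b$ with $\tilde e_jb\ne0$. The same holds in $M_{\mathbf C}$.*

**1.6.** Choose $\lambda$ with $\lambda$ and $\lambda+i$ dominant, and put $T={}^\omega L_v(\lambda)\otimes L_v(\lambda+i)$. Let $X=\xi\otimes\eta\in T^i$ be the product of the lowest and the highest weight vector. By [L1, 23.3], both $T$ and its classical counterpart are generated by $X$, with the defining relations
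$$E_j^{j\cdot\lambda+1}X=0=F_j^{j\cdot(\lambda+i)+1}X\qquad(j\in I).$$
These relations hold in $S$. Hence $S=T/N$, where $N$ is generated by the $T^\mu$ with $\mu\cdot\mu>2$.

The nonzero elements $zX$ $(z\in\dot{\mathbf B})$ are distinct and form the canonical basis $B$ of $T$ [L1, 24.3, 25.2]. Modulo $v^{-1}$ it is the tensor product of the bases of the two factors. It is therefore orthonormal modulo $v^{-1}$ for the product form, which is contravariant.

The pair $(T,B)$ is a based module. To obtain the required $\mathbf U_j$-submodules, fix the total weight modulo $\mathbf Zj$ and bound from below the weight of the second factor modulo $\mathbf Zj$. These subspaces are stable under the quasi-$R$-matrix, hence based.

We have $T=\mathbf U^+\mathbf U^-X=\mathbf U^-\mathbf U^+X$ and $T^i=E_iT^0$. This gives the following statement for $J=T$, and 1.5(b) then gives it in general.

(a) *Let $J$ be a based submodule of $T$. Then $J^\beta\subset\sum_jE_jJ$ for $\beta\in Q^+-\{0\}$, and $J^\beta\subset\sum_jF_jJ$ for $\beta\notin i+Q^+$. The same holds for $J_{\mathbf C}$.*

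**1.7.** Let $J$ be the span of those $b\in B$ which occur in some $zb'$, where $z\in\dot{\mathbf B}$ and $b'\in B$ has weight $\mu$ with $\mu\cdot\mu>2$. By 0.7(a) there is no cancellation in such products, so $J$ is a submodule. It contains $N$. We show:

(a) *$X\notin J$.*

Otherwise $1_i$ occurs in a product $zz'$, with $z\in\dot{\mathbf B}\cap1_i\dot{\mathbf U}1_\mu$, $z'\in\dot{\mathbf B}\cap1_\mu\dot{\mathbf U}1_i$ and $\mu\cdot\mu>2$. Its coefficient is a nonzero element of $\mathbf N[v,v^{-1}]$ fixed by $v\mapsto v^{-1}$. By 0.7(a),(b), some $v^n$ with $n\ge0$ then occurs in $(zz',1_i)$.

Let $\sharp$ be the anti-automorphism of $\dot{\mathbf U}$ which fixes the idempotents and exchanges $E_j$ and $F_j$. It preserves $\dot{\mathbf B}\cup(-\dot{\mathbf B})$ [L1, 26.3.2]. One checks on generators that
$$u^*=v^{(\nu\cdot\nu-\mu\cdot\mu)/2}u^\sharp\qquad(u\in1_\nu\dot{\mathbf U}1_\mu,\ \ \mu,\nu\in Q).$$
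Hence $(zz',1_i)=v^{1-\mu\cdot\mu/2}(z',z^\sharp)\in v^{-1}\mathbf Z[[v^{-1}]]$. This contradiction proves (a).

**1.8.** We show:

(a) *$J^0=N^0$.*

Call $b\in B\cap T^0$ *pure of colour $j$* if $l_j(b)=2$ and $l_k(b)=0$ for all $k\ne j$. Suppose that $b\in B\cap T^0$ has $l_j(b)>0$ for some $j$ and is not pure. Then $b\in N$. Indeed, if $l_j(b)\ge4$ then $b\in F_j^2T^{2j}$ by 1.5(a). If $l_k(b)>0$ for some $k\ne j$, the image of $b$ in $S$ lies in $t(S^j)\cap t(S^k)$, which is zero by 1.4(a).

Let $b,b'$ be pure of distinct colours $j,k$. Let $\mu(b',b)$ be the coefficient of $b'$ in $F_kE_kb$. We first show:

(b) *$\mu(b',b)$ is an integer, equal to the coefficient of $v^{-1}$ in $(b,b')$. In particular $\mu(b',b)=\mu(b,b')$.*

For $y\in T^0$ write $y=y_0+y_2+y_>$, where the three terms lie in sums of simple $\mathbf U_k$-modules of dimension $1$, $3$ and $>3$. This decomposition is orthogonal and compatible with the crystal basis. Thus $b_2,b_>,b'_>\in v^{-1}T_{\mathbf A}$, and $b'_0=0$ by 1.5(a).

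For $a\in B\cap T^0$ with $l_k(a)=2$, let $\mu_a$ be the coefficient of $a$ in $F_kE_kb$. Taking middle components gives
$$[2]\,b_2=\sum_a\mu_a\,a_2 .$$
Since $a_2-a\in T[k,4]$, the coefficient of $a$ in $b_2$ is $\mu_a/[2]$. So $\mu_a\in\mathbf A$. As $\mu_a\in\mathcal A$ is fixed by $v\mapsto v^{-1}$, it is an integer. Finally
$$(b,b')=(b_2,b'_2)+(b_>,b'_>)\in\mu_{b'}v^{-1}+v^{-2}\mathbf A.$$
This proves (b).

The element $F_iX\in B$ is not in $N$, so it is pure of colour $i$. It is not in $J$, by 1.7(a) and the congruence $E_iF_iX\equiv[2]X \bmod N$. Join two pure elements when $\mu\ne0$, and let $\Omega$ be the connected component of $F_iX$.

Since $J$ is a based submodule, (b) shows that a neighbour of an element of $J$ lies in $J$. Hence $\Omega\cap J=\emptyset$, and $\Omega$ is linearly independent in $T/J$. On the other hand, the span of $\Omega$ in $S^0$ contains $t(X)$ and is stable under all $F_kE_k$. By 1.1(a) and 1.4(a) it is all of $S^0$. So $S^0\to(T/J)^0$ is injective. This proves (a).

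**1.9.** We show:

(a) *$J=N$. Thus $S$ is a based module on which $\dot{\mathbf B}$ acts with coefficients in $\mathbf N[v,v^{-1}]$.*

The weights of $J/N\subset S$ are nonzero and lie in $Q^+\cup(-Q^+)$. A positive weight of least height, or a negative weight of greatest height, would contradict 1.6(a).

(b) *In the basis of $S$, the matrix of $c_{kj}$ $(k\ne j)$ has entries in $\mathbf N$ and is the transpose of that of $c_{jk}$. The $X_p$, for reduced $p$ ending in $j$, form a $\mathbf Z$-basis of $S^j_{\mathbf Z}$.*

By 1.5(a), $t$ maps the basis of $S^j$ bijectively onto the pure elements of colour $j$ in $S$. Since $F_kE_kt(x)=t(c_{kj}x)$, the first assertion follows from (a) and 1.8(b). Hence $X_p\in S_{\mathbf Z}$. By 1.2 and 1.4(a) the $X_p$ form an $\mathcal A$-basis of $S^j_{\mathcal A}$, and the second assertion follows.

(c) *$S_{\mathbf C}=T_{\mathbf C}/J_{\mathbf C}$ is the largest short classical module generated by an element of weight $i$.*

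That module is $T_{\mathbf C}/N'$ for some $N'\subset J_{\mathbf C}$. Its zero weight space is spanned by the $t(X_p)$ with $p$ reduced. These elements form an $\mathcal A$-basis of $S^0_{\mathcal A}$ by 1.2, so they are independent in $S_{\mathbf C}$. Hence $0$ is not a weight of $J_{\mathbf C}/N'$, and we conclude as in (a).

**1.10.** For a sequence $\mathbf j=(j_1,\dots,j_r)$ in $I$, let $L_{\mathbf j}\subset L_v(\lambda+i)$ be the span of the vectors $F_{j_r}^{n_r}\cdots F_{j_1}^{n_1}\eta$. This is a Demazure module. By [K1, §3] it is $\mathbf U^+$-stable and based, and its basis $B_{\mathbf j}$ has the following property.

(a) *Each $j$-string meets $B_{\mathbf j}$ in the empty set, in its top element, or in the whole string. The set $B_{\mathbf jj}$ is the union of the $j$-strings which meet $B_{\mathbf j}$.*

The subspace ${}^\omega L_v(\lambda)\otimes L_{\mathbf j}=\mathbf U^+(\xi\otimes L_{\mathbf j})$ of $T$ is stable under the quasi-$R$-matrix, hence based. Its basis again satisfies (a), by two consequences of the tensor product rule. First, the second factor of the top of a string is the top of its own string. Second, if $\tilde e_j$ acts on the first factor of an element, then so do all powers of $\tilde f_j$.

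Let $D_{\mathbf j}$ be the image of this subspace in $S$. It is based and its basis satisfies (a). We have $D_\emptyset=\mathbf U^+X$ and $D_{\mathbf jj}=\sum_nF_j^nD_{\mathbf j}$.

Suppose that the part of $D_{\mathbf j}$ of positive height is $\mathbf U^+P$, with $P$ its part of height $1$. By the formulas in 1.2, the part of $D_{\mathbf jj}$ of positive height is then $\mathbf U^+(P+\sum_kc_{kj}P_j)$. By induction we obtain:

(b) *$D_{\mathbf j}^k$ is spanned by the $X_q$ such that $q$ is reduced, $q$ ends in $k$, and $q'$ is a subsequence of $\mathbf j$.*

**1.11.** For reduced paths, write $q\preceq p$ if they have the same last term and $q'$ is a subsequence of $p'$. By 1.10(b), the span of $\{X_q;\,q\preceq p\}$ is based. Using 1.9(b), we can therefore label the basis elements of $S$ of height $1$ as $b_p$, with
$$b_p\in X_p+\sum_{q\prec p}\mathbf ZX_q.$$
We show:

(a) *Suppose that $\Gamma$ is bipartite, that $p$ ends in $j$ and that $k$ is adjacent to $j$. Then $c_{kj}b_p=b_{pk}+b_{p'}$, where the first term is omitted unless $pk$ is reduced and the second is omitted unless $p'$ ends in $k$.*

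Suppose that $b_q$ occurs in $c_{kj}b_p$. Since $c_{kj}b_p\in D_p$, the sequence $q'$ is a subsequence of $p$. By the symmetry in 1.9(b), $p'$ is a subsequence of $q$. The lengths of $p$ and $q$ have different parity, so $q'=p$ or $q=p'$. In the first case the coefficient is $1$ by triangularity. In the second case it is $1$ by symmetry and the first case.

**1.12.** Let $M=\bigoplus_iS(i)$, with generators $X^{(i)}$ and basis $B_M$. Define $\pi:M\to\Lambda$ by $X^{(i)}\mapsto X_i$. Its kernel is the image of the homomorphism
$$g:M'=\bigoplus_{i\ne j}S(j)\to M$$
which sends the generator indexed by $(i,j)$ to $c_{ji}X^{(i)}-(i\cdot j)X^{(j)}$. We show:

(a) *$g(M'_{\mathbf Z})\subset M_{\mathbf Z}$.*

The map $g$ preserves the $\mathcal A$-forms and commutes with the bar involutions. It is therefore enough to show that $g(b)\in M_{\mathbf A}$ for every basis element $b$. In height $1$ this follows from 1.9(b).

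If $b$ has height $\ge2$, then $b\in E_jM'$ for some $j$, by 1.2 and 1.5(b). Hence $b=\tilde E_j\tilde F_jb$, and $g(b)=\tilde E_jg(\tilde F_jb)$ lies in $M_{\mathbf A}$ by induction on height. In height $\le0$ we use $b=\tilde F_j\tilde E_jb$ and descending induction. This proves (a).

Put $\Lambda_{\mathbf Z}=\pi(M_{\mathbf Z})$. By (a), we have $\Lambda=\mathbf Q(v)\otimes\Lambda_{\mathbf Z}$ and $\Lambda_{\mathcal A}=\mathcal A\otimes\Lambda_{\mathbf Z}$. The lattice $\Lambda_{\mathbf A}=\mathbf A\otimes\Lambda_{\mathbf Z}=\pi(M_{\mathbf A})$ is stable under $\tilde E_j,\tilde F_j$. These induce operators $\tilde e_j,\tilde f_j$ on $\Lambda_{\mathbf Z}$ which commute with $\pi$. By 1.9(b), $\Lambda^j_{\mathbf Z}=\mathbf ZX_j$.

**1.13.** Let $C\subset B_M$ be the union of the connected components of the crystal which contain a generator $X^{(i)}$. Put $\mathcal B'=\pm\pi(C)$. The set $\mathcal B'\cup\{0\}$ is stable under all $\tilde e_j,\tilde f_j$.

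For $b\in C$, some word in these operators carries $\pi(b)$ to some $X_i$. So $\pi(b)$ is nonzero and is not divisible in $\Lambda_{\mathbf Z}$ by any integer $>1$. Hence the elements of $\mathcal B'$ of height $1$ are the $\pm X_j$. It follows that those of heights $0$ and $-1$ are the $\pm t_j$ and the $\pm X_{-j}$.

Any $b\in B_M$ is obtained by a word in the $\tilde e_j,\tilde f_j$ from some $b_0\in B_M$ of height $1$. If $\pi(b_0)=nX_j$, we apply the same word to $X^{(j)}$ and find
$$\pi(b)\in n\,\pi(C)\cup\{0\}.\tag{a}$$
Thus $\mathcal B'$ spans $\Lambda_{\mathbf Z}$.

**1.14.** The graded dual of $\Lambda$, on which $\mathbf U$ acts through $*$, is short. The linear forms dual to the $X_i$ satisfy 0.3(a). This gives a contravariant form on $\Lambda$ with $(X_i,X_i)=1$. It is clearly unique, hence symmetric, and it takes values in $\mathcal A$ on $\Lambda_{\mathcal A}$. We show:

(a) *For $b,b'\in\mathcal B'$, we have $(b,b)\in1+v^{-1}\mathbf A$, and $(b,b')\in v^{-1}\mathbf A$ unless $b'=\pm b$.*

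In heights $0,\pm1$ this follows from $(X_{\pm j},X_{\pm j})=1$, $(t_j,t_j)=1+v^{-2}$ and $(t_j,t_k)=(j\cdot k)v^{-1}$ for $j\ne k$.

Let $b,b'$ have the same weight $\beta$, with $h(\beta)\ge2$. As in 1.12, choose $j$ with $b\in E_j\Lambda$ and $\tilde f_jb\ne0$. Write
$$b=\sum_{n\ge1}E_j^{(n)}y_n,\qquad b'=\sum_{n\ge0}E_j^{(n)}y'_n,$$
where $y_n,y'_n\in\Lambda_{\mathbf A}$ are killed by $F_j$ and zero terms are omitted. Terms with different $n$ are orthogonal. Moreover $(E_j^{(s)}y_n,E_j^{(s)}y_n')\in(1+v^{-1}\mathbf A)(y_n,y'_n)$ for $s\le n$.

The $y_n$ have smaller positive height, so $(y_n,y'_n)\in\mathbf A$ for $n\geq 1$ by induction. Hence
$$(b,b')\equiv(\tilde f_jb,\tilde f_jb')\mod v^{-1}\mathbf A.$$
If $\tilde f_jb'=\pm\tilde f_jb$, then $b'=\tilde e_j\tilde f_jb'=\pm b$. So (a) follows by induction. Negative heights are treated in the same way.

By (a), $\mathcal B'$ is a signed basis of $\Lambda_{\mathcal A}$ which is orthonormal modulo $v^{-1}$. Its elements are fixed by the bar involution, so $\mathcal B'=\mathcal B$ by [L1, 14.2.2].

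By (a) the form is also nondegenerate. A nonzero submodule of $\Lambda$ therefore cannot be orthogonal to all $X_i$. So it contains some $X_i$, and then all of them because $\Gamma$ is connected. This proves 0.4(a) and 0.4(b).

**1.15.** Suppose that $\Gamma$ is bipartite. Put $X_j'=\epsilon(j)X_j$, so that $c_{kj}X'_j=m_{jk}X'_k$ for $k\ne j$. Define $\pi':M\to\Lambda$ by $X^{(i)}\mapsto X_i'$.

For a reduced path $p$ ending in $j$, write $\pi'(b_p)=n(p)X'_j$. Let $pk$ be reduced. By 1.11(a), either $n(pk)=m_{jk}n(p)$, or else $m_{jk}\ge2$ and $n(pk)=m_{jk}n(p)-n(p')$. By induction $n(pk)\ge n(p)\ge1$.

Put $\mathbf B=\pi'(C)$, so that $\mathcal B=\mathbf B\cup(-\mathbf B)$. The elements of $\mathbf B$ of height $1$ are the $X'_j$. Moving elements to height $1$ by crystal operators, we see that $\mathbf B\cap(-\mathbf B)=\emptyset$. So $\mathbf B$ is a basis.

As in 1.13(a), $\pi'$ sends every element of $B_M$ to a nonnegative integer multiple of an element of $\mathbf B$. Now 0.4(c) follows from 1.9(a). Theorem 0.4 is proved.

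## 2. Proof of Theorem 0.5

**2.1.** The assertion on the weights follows from 1.2. The twist of $\Lambda$ by the involution exchanging $E_j$ and $F_j$ is generated by the $X_{-i}$. These satisfy 0.3(a), by 1.1(a). Hence the twist is isomorphic to $\Lambda$, and $\dim\Lambda^{-\beta}=\dim\Lambda^\beta$.

Let $\mathcal K=\{\beta\in Q^+-\{0\};\ j\cdot\beta\le0\text{ for all }j\}$ and let $\beta\in\mathcal K$. Since $\gamma_w\cdot\gamma_w=2h(\gamma_w)$, we have
$$(\beta-\gamma_w)\cdot(\beta-\gamma_w)=\beta\cdot\beta-2\beta\cdot\gamma_w+2h(\gamma_w).$$
This is $\le2$ for only finitely many $w$. If $\gamma_w-\beta\in Q^+$, it is at least $2h(\gamma_w)\ge2h(\beta)\ge4$. Thus:

(a) *Only finitely many $\beta-\gamma_w$ are weights of $\Lambda$, and those which are lie in $Q^+-\{0\}$.*

**2.2.** We show that for $\beta\in\mathcal K$,
$$\sum_{w\in W}(-1)^{l(w)}\dim\Lambda^{\beta-\gamma_w}=0.\tag{a}$$

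Put $\sigma(\mu)=(-1)^{l(w)}$ if $\mu+\rho=w(\rho-\beta)$, and $\sigma(\mu)=0$ if there is no such $w$. This is well defined since $\rho-\beta$ is strictly dominant. The function $\sigma$ is supported on $-Q^+$ and satisfies $\sigma(s_j\mu-j)=-\sigma(\mu)$. By $W$-invariance and 2.1, the left side of (a) is the finite sum of $\sigma(\operatorname{wt}b)$ over $b\in\mathcal B/\pm$.

For a sequence $\mathbf j$, let $\mathcal B_{\mathbf j}\subset\mathcal B/\pm$ consist of the elements having a nonzero multiple of the form $\pi(a)$, where $a$ is a basis element of one of the subspaces $D_{\mathbf j}\subset S(i)$. If $\pi(a)=nb\ne0$, then $\pi$ maps the $j$-string of $a$ bijectively onto $n$ times the $j$-string of $b$. Hence the sets $\mathcal B_{\mathbf j}$ satisfy 1.10(a).

It follows that $\mathcal B_{\mathbf jj}-\mathcal B_{\mathbf j}$ is a disjoint union of $j$-strings with their top elements removed. The weights of such a truncated string are permuted by $\mu\mapsto s_j\mu-j$, so $\sigma$ sums to zero on it. Thus the sum of $\sigma(\operatorname{wt}b)$ over $\mathcal B_{\mathbf j}$ does not depend on $\mathbf j$.

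For $\mathbf j=\emptyset$ this sum is zero, since all the weights are positive. Any finite subset of $\mathcal B/\pm$ lies in some $\mathcal B_{\mathbf j}$. This proves (a).

**2.3.** Let $\chi$ be the left side of the formula in 0.5. Let $\Phi$ and $\Delta$ be the numerator and the denominator of the right side. For $\alpha\in R_w$, the element $\gamma_w-\alpha$ is a sum of $l(w)-1$ distinct positive roots. Hence $\Phi$ is a well defined series supported on $Q^+$. Each of $\chi,\Phi,\Delta$ has finite support on every coset of $\mathbf Zj$, so $s_j$ can be applied to these series and to their products.

Put $\kappa_w=\sum_{\alpha\in R_w}(e^\alpha-e^{-\alpha})$. We have $s_j\kappa_w=\kappa_{s_jw}-\kappa_{s_j}$ and $s_j\chi=\chi-\kappa_{s_j}$. Therefore both $f=e^{-\rho}\Phi$ and $f=e^{-\rho}\Delta\chi$ satisfy
$$s_jf=-f+\kappa_{s_j}e^{-\rho}\Delta.$$
So $e^{-\rho}(\Delta\chi-\Phi)$ is $W$-anti-invariant.

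Suppose that $\Delta\chi-\Phi\neq0$, and let $e^\beta$ be one of its terms of least height. Anti-invariance gives $j\cdot\beta\le0$ for all $j$. Both $\Delta\chi$ and $\Phi$ have constant term $|I|$, so $\beta\in\mathcal K$. By 2.1(a) and 2.2(a), $e^\beta$ does not occur in $\Delta\chi$. It must then occur in $\Phi$, so $\rho-\beta=w\rho\pm\alpha$ for some $w$ and $\alpha\in R_w$.

Now $\alpha\cdot(\rho-\beta)\ge1$ and $\alpha\cdot w\rho\le-1$. Hence the sign is $+$ and $\alpha\cdot w\rho=-1$. Then $\rho-\beta=s_\alpha w\rho$ is dominant and conjugate to $\rho$, so $\beta=0$. This contradiction proves Theorem 0.5.

## 3. Proof of Theorem 0.6

**3.1.** Let $\Lambda_{\mathbf C}$ be the classical module obtained from $\Lambda_{\mathcal A}$ at $v=1$. It has the same character as $\Lambda$. By 1.12(a) it is the cokernel of $M'_{\mathbf C}\to M_{\mathbf C}$. So 1.9(c) gives:

(a) *$\Lambda_{\mathbf C}$ is the largest short classical module generated by elements $X_i$ satisfying 0.3(a).*

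In particular there is a surjection $\tau:\Lambda_{\mathbf C}\to\mathfrak g$ with $\tau(X_i)=e_i$. Since $\tau(t_i)=-h_i$, its kernel $Z$ is zero in heights $0,\pm1$. Hence $Z$ is the direct sum of two submodules $Z^\pm$, with weights in $\pm Q^+$.

**3.2.** We refer to [Kc2] for vertex algebras and Lie conformal algebras. We consider Lie conformal algebras $\mathfrak M=\bigoplus\mathfrak M^\beta_n$, graded by $Q\times\mathbf Z$ and generated by elements $x_i\in\mathfrak M^i_1$. Here $\partial$ raises $n$ by $1$, and the product $a_{(k)}b$ of elements of degrees $n,n'$ has degree $n+n'-k-1$. Such an algebra is spanned by the elements
$$\partial^r\,x_{i_1(k_1)}\cdots x_{i_s(k_s)}x_j\qquad(r,k_1,\dots,k_s\ge0),\tag{a}$$
which have degree $n=1+r-\sum k_a$. Its enveloping vertex algebra $\mathcal V(\mathfrak M)$, with vacuum $\mathbf 1$, is isomorphic as a graded vector space to the symmetric algebra of $\mathfrak M$.

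Call $\mathfrak M$ *admissible* if in $\mathcal V(\mathfrak M)$ we have
$$x_{i(k)}x_i=0\quad(k\ge0),\qquad x_{j(k)}\,x_{i(-1)}^r\mathbf 1=0\quad(i\ne j,\ k\ge m_{ij},\ r\ge1).\tag{b}$$
The second family of conditions is equivalent to the vanishing of the elements
$$\big((\operatorname{ad}x_{i(-1)})^r\,x_{j(k)}\big)\mathbf 1\in\mathfrak M^{ri+j}_{r-k}\qquad(k\ge m_{ij},\ r\ge1).\tag{c}$$
These are universal expressions in $\partial$ and the products of $\mathfrak M$. Hence if $\mathfrak M,\mathfrak M'$ are admissible, so is the subalgebra of $\mathfrak M\times\mathfrak M'$ generated by the $(x_i,x_i)$.

Let $V=\bigoplus V^\beta_n$ be the vertex algebra of the even lattice $Q$. We have $V_n^\beta=0$ for $n<\beta\cdot\beta/2$, and $\partial$ is injective on $V^\beta$ for $\beta\ne0$. Let $\mathfrak L\subset V$ be the Lie conformal algebra generated by the $x_i=e^i$. It is admissible, because in $V$ we have $x_{i(k)}x_j=0$ for $k\ge-i\cdot j$; in particular $x_{i(-1)}^2\mathbf 1=0$.

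**3.3.** For partitions $\lambda,\mu$ put $\langle\lambda,\mu\rangle=\sum_{s,s'}\min(\lambda_s,\mu_{s'})$. Put $b_\lambda(q)=\prod_{k\geq1}\prod_{r=1}^{n_k}(1-q^r)$, where $n_k$ is the number of parts of $\lambda$ equal to $k$. Let
$$H=\sum_{\boldsymbol\lambda=(\lambda^i)_{i\in I}}\frac{q^{\frac12\sum_{i,j}(i\cdot j)\langle\lambda^i,\lambda^j\rangle}}{\prod_ib_{\lambda^i}(q)}\;e^{\sum_i|\lambda^i|i}.$$
We show:

(a) *If $\mathfrak M$ is admissible, then $\sum\dim\mathcal V(\mathfrak M)^\beta_n\,q^ne^\beta\le H$, coefficient by coefficient.*

Fix $\beta=\sum\beta_ii$, and take $\beta_i$ variables of colour $i$ for each $i$. For a linear form $\xi$ on $\mathcal V(\mathfrak M)^\beta_n$, the series $\xi(\prod_ax_{i_a}(z_a)\mathbf 1)$ is the expansion of a rational function $f_\xi$. This function determines $\xi$ and is homogeneous of degree $n-h(\beta)$. It is symmetric in the variables of each colour, and has poles only where two variables of different colours coincide.

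Given $\boldsymbol\lambda$ with $|\lambda^i|=\beta_i$, divide the variables of colour $i$ into groups whose sizes are the parts of $\lambda^i$. Denote by $i_s$ and $r_s$ the colour and the size of the group $s$. Let $\varphi_{\boldsymbol\lambda}f$ be obtained from $f$ by setting all variables in each group $s$ equal to $y_s$.

Choose a total order on the $\boldsymbol\lambda$ which refines the product of the lexicographic orders. Suppose that $\varphi_{\boldsymbol\mu}f_\xi=0$ for all $\boldsymbol\mu>\boldsymbol\lambda$. We claim that
$$\varphi_{\boldsymbol\lambda}f_\xi=G(y)\prod_{s<s'}(y_s-y_{s'})^{(i_s\cdot i_{s'})\min(r_s,r_{s'})}\tag{b}$$
for a polynomial $G$.

First consider groups of different colours $i,j$ and sizes $r,r'$. The field $x_i(y)^r$ corresponds to the vector $x_{i(-1)}^r\mathbf 1$. By 3.2(b), it has a pole of order at most $m_{ij}$ with each $x_j(z)$. So the pole between the two groups has order at most $m_{ij}r'$. By symmetry it also has order at most $m_{ij}r$.

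Next let $r_1\ge r_2\ge\dots$ be the sizes of the groups of colour $i$. Specialize the variables of the other colours and those in the first $s-1$ groups of colour $i$. By our assumption, the result vanishes when $r_s+1$ of the remaining variables coincide. On that locus its first derivatives in these $r_s+1$ variables are equal, by symmetry, and have sum zero. So they vanish too.

Thus, after we specialize the group $s$ as well, the function is divisible by $(y_s-z)^2$ for each remaining variable $z$ of colour $i$. This gives the factor $(y_s-y_{s'})^{2r_{s'}}$ for $s'>s$, and proves (b).

The polynomial $G$ is symmetric in the $y_s$ of given colour and size. The degree of the product in (b), increased by $h(\beta)$, is $\frac12\sum(i\cdot j)\langle\lambda^i,\lambda^j\rangle$. Filtering the space of all $f_\xi$ by the kernels of the $\varphi_{\boldsymbol\lambda}$, we obtain (a).

**3.4.** We show:

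(a) *For $\mathfrak M=\mathfrak L$, equality holds in 3.3(a).*

We must show that every homogeneous $G$ with the stated symmetry occurs in 3.3(b). Order the variables by colour. In $V$ we have, up to a constant sign,
$$\prod_ax_{i_a}(z_a)\mathbf 1=\prod_{a<b}(z_a-z_b)^{i_a\cdot i_b}\exp\Big(\sum_{n\geq1}\sum_a\frac{z_a^n}{n}\,i_a(-n)\Big)e^{\sum i_a}.$$
Applying linear forms, we obtain the first product on the right multiplied by an arbitrary polynomial which is symmetric in each colour.

Fix $\boldsymbol\lambda$. Let $l$ be its largest part, and put $\beta^{(r)}=\sum_{s:\,r_s\ge r}i_s$ for $1\le r\le l$. There is a homomorphism of vertex algebras $\mathcal V(\mathfrak L)\to V^{\otimes l}$ which sends $x_i$ to the sum of its $l$ copies. Let $\xi$ be the pullback of a product of linear forms on the $V^{\beta^{(r)}}$.

Then $f_\xi$ is a sum over all distributions of the variables into blocks of types $\beta^{(1)},\dots,\beta^{(l)}$. Each term is a product over the blocks. The $r$-th block contributes $\prod_{a<b}(z_a-z_b)^{i_a\cdot i_b}$ times a polynomial $G_r$ in its variables, symmetric in each colour, which we may choose freely.

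A term survives $\varphi_{\boldsymbol\mu}$ only if no block contains two variables of one group. This forces $\mu^i\le\lambda^i$ in the dominance order for all $i$. Hence $\varphi_{\boldsymbol\mu}f_\xi=0$ for $\boldsymbol\mu>\boldsymbol\lambda$.

For $\boldsymbol\mu=\boldsymbol\lambda$, it forces the $r$-th block to contain exactly one variable from each group of size $\ge r$. All surviving terms are then equal, and $G$ is a nonzero multiple of $\prod_rG_r(y_s;\,r_s\ge r)$. Such products span an algebra which contains the power sums of the $y_s$ of each colour and size. This proves (a).

Write $A_\beta(q)=\sum_ka_{\beta,k}q^k$. Hua's formula [Hu], with $q$ replaced by $q^{-1}$, reads
$$H=\prod_{\beta,k}\ \prod_{r\ge1}(1-q^{r-k}e^\beta)^{-a_{\beta,k}}.$$
Comparing this with the character of the symmetric algebra of $\mathfrak L$, we get $\dim\mathfrak L^\beta_n=\sum_{k\ge1-n}a_{\beta,k}$. In particular,
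$$\dim\big(\mathfrak L_1^\beta/\partial^2\mathfrak L^\beta_{-1}\big)=A_\beta(0)+A'_\beta(0).\tag{b}$$
We also obtain:

(c) *Every admissible $\mathfrak M$ is a quotient of $\mathfrak L$.*

Indeed, the subalgebra of $\mathfrak L\times\mathfrak M$ generated by the $(x_i,x_i)$ is admissible and maps onto both factors. By (a) and 3.3(a), its map to $\mathfrak L$ is bijective.

**3.5.** We show:

(a) $\dim\Lambda^\beta\ge A_\beta(0)+A'_\beta(0)$.

The zero modes of the $e^{\pm i}$, suitably normalized, make $V_1$ a classical module [Bo]. It is short. We have $F_ix_i=-i(-1)\mathbf 1$, so the $x_i$ satisfy 0.3(a). By 3.1(a) there is a homomorphism $\Lambda_{\mathbf C}\to V_1$ with $X_i\mapsto x_i$.

Let $P$ be the image of the part of positive height. It is spanned by the elements 3.2(a) with $r=k_1=\dots=k_s=0$. By 3.4(b), it is enough to show that $\mathfrak L_1=P+\partial^2\mathfrak L_{-1}$.

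The right side is stable under the $x_{j(0)}$, which commute with $\partial$. By 3.2(a), it therefore suffices to show that it contains $\partial(x_{i(1)}y)$ for $y\in P$. Skew symmetry gives
$$\partial(x_{i(1)}y)\equiv x_{i(0)}y+y_{(0)}x_i\mod\partial^2\mathfrak L_{-1}.$$
The operator $y_{(0)}$ is a Lie polynomial in the $x_{j(0)}$, so both terms on the right lie in $P$. This proves (a).

**3.6.** We prove the opposite inequality. Let $\mathfrak g^+$ and $\Lambda^+_{\mathbf C}$ be the parts of positive height. Form the Lie algebra $\mathfrak a=\mathfrak g^+\ltimes\Lambda_{\mathbf C}^+$, in which $\Lambda^+_{\mathbf C}$ is an abelian ideal.

Let $\mathbf C[\partial]\otimes\mathfrak a$ be its current conformal algebra. Thus $a_{(0)}b=[a,b]$ and $a_{(k)}b=0$ for $a,b\in\mathfrak a$ and $k>0$. Give $\mathfrak g^+$ the degree $n=1$ and $\Lambda^+_{\mathbf C}$ the degree $n=0$.

For $y\in\Lambda^+_{\mathbf C}$ put $\hat y=\tau(y)+\partial y$. Let $\mathfrak N$ be the subalgebra generated by the $x_i=\hat X_i$. We have
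$$x_{i(0)}\hat y=\widehat{E_iy},\qquad x_{i(1)}\hat y=E_iy+\tau(y)X_i\in Z^+.$$
Hence $\mathfrak N_1$ contains all $\hat y$, and $\mathfrak N_0\subset Z^+$ by 3.2(a). Clearly $\mathfrak N_n=0$ for $n<0$.

We check that $\mathfrak N$ is admissible. The first condition in 3.2(b) holds because $\mathfrak a^{2i}=0$. The element 3.2(c) vanishes if $r>m_{ij}$, because then $\mathfrak a^{ri+j}=0$. It also vanishes if $r<k$. In the remaining case $r=k=m_{ij}$, it lies in the weight space of $Z$ for the weight $s_i(j)$. This space is zero since $Z^j=0$.

By 3.4(c), $\mathfrak N_1^\beta$ is a quotient of $\mathfrak L^\beta_1/\partial^2\mathfrak L^\beta_{-1}$. Since $y\mapsto\hat y$ is injective, 3.4(b) gives $\dim\Lambda^\beta\le A_\beta(0)+A'_\beta(0)$. Theorem 0.6 is proved.

## 4. Applications

**4.1.** Let $\nu$ be a dominant weight which is not in $Q^+$. In indefinite type this excludes only $\nu=0$. Recall that $\mathcal K$ was defined in 2.1. We show that, in the category of classical modules:

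(a) *$\operatorname{Ext}^1(\mathfrak g,L(\nu))=0$ unless $\nu=-\beta$ with $\beta\in\mathcal K$. In that case*
$$\dim\operatorname{Ext}^1(\mathfrak g,L(-\beta))=-\sum_{w\in W}(-1)^{l(w)}\dim\mathfrak g^{\beta-\gamma_w}.$$
*Every such extension is a pushout of $0\to Z\to\Lambda_{\mathbf C}\to\mathfrak g\to0$.*

Let $0\to L(\nu)\to Y\to\mathfrak g\to0$ be exact. Then $Y$ is integrable. Since $L(\nu)$ has no weight in $Q^+$, each $e_i$ has a unique lift to $Y^i$, and these lifts satisfy 0.3(a).

For $\lambda$ large, the lift of $e_i$ defines a homomorphism $T_{\mathbf C}\to Y$, with $T$ as in 1.6. By 1.9(c) it maps $J_{\mathbf C}$ into $L(\nu)$. By 1.6(a), the image of $J_{\mathbf C}$ does not contain the highest weight vector, so it is zero. Thus the lifts generate a short module, and by 3.1(a) the map $\tau$ lifts to $\Lambda_{\mathbf C}\to Y$.

This shows that $\operatorname{Hom}(Z,L(\nu))\to\operatorname{Ext}^1(\mathfrak g,L(\nu))$ is surjective. It is injective because $\operatorname{Hom}(\Lambda_{\mathbf C},L(\nu))=0$.

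We have $\operatorname{Hom}(Z^+,L(\nu))=0$. By complete reducibility [Kc1, 10.7], $Z^-$ is a direct sum of modules $L(-\beta)$ with $\beta\in\mathcal K$. By the Weyl–Kac formula and 2.1, the multiplicity of $L(-\beta)$ is
$$\sum_w(-1)^{l(w)}\big(\dim\Lambda^{\beta-\gamma_w}-\dim\mathfrak g^{\beta-\gamma_w}\big).$$
Now (a) follows from 2.2(a).

When the Cartan matrix is invertible, $\mathfrak g$ is isomorphic to its contravariant dual. Then (a) also computes $\operatorname{Ext}^1(L(\nu),\mathfrak g)$, which is the form in which the question arises in [BKS] for $E_{11}$.

For instance, let $\delta$ be the null root of the subdiagram $E_9$ of $E_{10}$ or $E_{11}$. For $\beta=n\delta$ with $n\ge1$, the dimension is $9-8=1$. The case $n=1$ corresponds to the extensions found in [BKPPS] and [CP].

**4.2.** We show:

(a) *If $\Gamma$ is a tree which is not a Dynkin diagram, then no $\mathbf U$-module has the character of $\mathfrak g$.*

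For a tree there is exactly one reduced path from $i$ to each vertex. The elements $X_p\in S(i)$, with alternating signs, satisfy 0.3(a). So $S(i)\cong\Lambda$, which is simple.

A module with the character of $\mathfrak g$ is short and has a nonzero vector of weight $i$. It therefore contains $\Lambda$. But $\Gamma$ contains an affine diagram, say with $r+1$ vertices and null root $\delta$. By 2.2(a) we have $\dim\Lambda^\delta=r+1$, while $\dim\mathfrak g^\delta=r$. This proves (a). It applies to $E_n$ for all $n\ge9$.

**4.3.** Formula 2.2(a), together with $W$-invariance and the value $1$ on real roots, computes the numbers $A_\beta(0)+A'_\beta(0)$ recursively.

In type $E_{10}$, the roots with $\beta\cdot\beta=0$ have multiplicity $8$ in $\mathfrak g$ and $9$ in $\Lambda$. For the element $\beta\in\mathcal K$ with $\beta\cdot\beta=-2$ we get $\dim\Lambda^\beta=9\cdot9+1-29=53$. Its multiplicity in $\mathfrak g$ is $44$, so $A'_\beta(0)=9$.

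For the graph with two vertices and three edges we get:

| $\beta$ | $(1,1)$ | $(2,2)$ | $(2,3)$ | $(3,3)$ |
|---|---|---|---|---|
| $\dim\mathfrak g^\beta$ | 1 | 1 | 2 | 3 |
| $\dim\Lambda^\beta$ | 2 | 4 | 5 | 10 |
| $A'_\beta(0)$ | 1 | 3 | 3 | 7 |
| $\dim\operatorname{Ext}^1(\mathfrak g,L(-\beta))$ | 1 | 1 | 0 | 1 |
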